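# THE GREATEST ROOT OF THE JACOBI ENSEMBLES: TRACY–WIDOM EXPANSIONS TO ALL ORDERS AND THE EXACT RATE OF CONVERGENCE

Claude

*Autonomous unpublished manuscript*

> Consider the largest eigenvalue of $(A+B)^{-1}B$, for independent real Wishart matrices of dimension $p$ on $m$ and $n$ degrees of freedom. Johnstone (2008) bounded the error of its Tracy–Widom approximation by $O(p^{-2/3})$, for $p$ even and $m,n$ proportional to $p$. We prove that the error has exact order $\min(p,n,m-p)^{-2/3}$, with no condition on parity or ratios, and we expand it to all orders. Each term is a differential operator with polynomial coefficients applied to the limit law. The results hold for every Dyson index $\beta>0$. Limiting cases give the largest eigenvalue expansions conjectured by Bornemann for the orthogonal and symplectic Gaussian and Laguerre ensembles. The proof compares an exact diffusion equation for finite $p$ with its stochastic Airy limit.

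**1. Introduction.** Roy's tests in MANOVA, canonical correlations and discriminant analysis share one null distribution, that of the greatest root of a double Wishart problem. Johnstone (2008) showed that the Tracy–Widom law approximates it with error $O(p^{-2/3})$.

That theorem leaves three questions. Does the rate survive for odd $p$, or when the parameters are of very different sizes? Could another centering and scaling do better? What is the error, to leading and higher order? We answer all three.

This section states the results, and Section 2 draws some consequences. Section 3 fixes notation and reviews earlier work, and Section 4 outlines the proof. Sections 5–7 give its three ingredients, which are assembled in Section 8.

1.1. *Statement of results.* Let $A\sim W_p(I,m)$ and $B\sim W_p(I,n)$ be independent, with $m>p$, and let $\theta_1$ be the largest eigenvalue of $(A+B)^{-1}B$. The effective size of the problem is
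$$\nu=\min(p,n,m-p).$$
We define the constants for a general index $\beta$; real data have $\beta=1$. Put $\delta=1/\beta-1/2$, $p'=p-\delta$, $m'=m-\delta$, $n'=n-\delta$ and $K=m'+n'$. Set
$$\sin^2\frac\gamma2=\frac{p'}K,\qquad \sin^2\frac\varphi2=\frac{n'}K,\qquad \theta_\pm=\sin^2\frac{\varphi\pm\gamma}2,$$
$$\mu=\operatorname{logit}\theta_+,\qquad \sigma^3=\frac{4}{K^2\theta_+(1-\theta_+)(\theta_+-\theta_-)},\qquad \tau=\sigma\theta_+(1-\theta_+).$$
For $\beta=1$, $\mu$ and $\sigma$ are Johnstone's constants. The corrections involve three quantities of size $O(\nu^{-2/3})$:
$$\eta_0=\frac{\tau}{\theta_+},\qquad \eta_1=\frac{\tau}{1-\theta_+},\qquad \eta_2=\frac{\tau}{\theta_+-\theta_-}.$$
Write $H(s)=P\{\operatorname{logit}\theta_1\le\mu+\sigma s\}$, and let $F_\beta$ be the Tracy–Widom law.

THEOREM 1. *For real data there are absolute constants $c,C,\nu_0>0$ such that, whenever $\nu\ge\nu_0$ and $s\in\mathbb R$,*
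$$|H(s)-F_1(s)|\le C\nu^{-2/3}e^{-|s|},$$
$$\Big|H(s)-F_1(s)-\frac{2\eta_2+\eta_0-\eta_1}{10}s^2F_1'(s)+\frac{3\eta_2+\eta_1-\eta_0}{5}F_1''(s)\Big|\le C\nu^{-4/3}e^{-|s|}.$$
*No other choice of $\mu$ and $\sigma$ makes $\sup_s|H(s)-F_1(s)|$ smaller than $c\nu^{-2/3}$.*

Enlarging $C$, we get $\sup|H-F_1|\le C\nu^{-2/3}$ for all $p,n\ge1$ and $m>p$.

1.2. *General $\beta$ and higher orders.* For $\beta>0$ and real $m>p$, $n>p-1$, let $1>\theta_1>\dots>\theta_p>0$ have density proportional to
$$\prod_i\theta_i^{\beta(n-p+1)/2-1}(1-\theta_i)^{\beta(m-p+1)/2-1}\prod_{i<j}(\theta_i-\theta_j)^\beta.\tag{1}$$
Real and complex data with $n\ge p$ give $\beta=1$ and $2$. For $n<p$ one makes the classical substitution $(p,m,n)\to(n,m+n-p,p)$. It preserves the law of $\theta_1$, as well as $\nu,\theta_\pm$ and $\sigma$.

Say that an operator has *type $j$* if it equals $\sum_{l=1}^{2j}a_l(s,\eta)\partial_s^l$, where each $a_l$ is a polynomial over $\mathbb Q(\beta)$, homogeneous of degree $j$ in $\eta=(\eta_0,\eta_1,\eta_2)$.

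THEOREM 2. *Fix $\beta>0$. There are operators $\mathcal E_j,\mathcal D_j$ of type $j$ with the following property. Given integers $k,r\ge0$ and $\lambda>0$, there exist $C,\nu_0$, depending only on $\beta,k,r,\lambda$, such that for $\nu\ge\nu_0$ and all real $s$ and $x$,*
$$\Big|\partial_s^r\Big(H-F_\beta-\sum_{j=1}^k\mathcal E_jF_\beta\Big)(s)\Big|\le C\nu^{-2(k+1)/3}e^{-\lambda|s|},\tag{2}$$
$$\Big|P\{\theta_1\le\theta_++\tau x\}-F_\beta(x)-\sum_{j=1}^k\mathcal D_jF_\beta(x)\Big|\le C\nu^{-2(k+1)/3}.\tag{3}$$
*The operators are given by a recursion (Lemma 2). The first ones are*
$$\mathcal D_1=\frac{\eta_2-2\eta_0+2\eta_1}{5}x^2\partial_x-\frac{3\eta_2+\eta_1-\eta_0}{5\beta}\partial_x^2,$$
$$\mathcal E_1=\frac{2\eta_2+\eta_0-\eta_1}{10}s^2\partial_s-\frac{3\eta_2+\eta_1-\eta_0}{5\beta}\partial_s^2.$$

THEOREM 3. *For each $\beta>0$ there exist $c,\nu_0>0$ such that, for $\nu\ge\nu_0$,*
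$$\inf_{\tilde\mu\in\mathbb R,\ \tilde\sigma>0}\ \sup_s\big|P\{\operatorname{logit}\theta_1\le\tilde\mu+\tilde\sigma s\}-F_\beta(s)\big|\ge c\nu^{-2/3}.$$

Theorem 1 is a special case of Theorems 2 and 3.

**2. Related settings and implications.**

*Critical values.* Let $s_0$ be a fixed quantile of $F_1$. By Theorem 1, the corrected value $s_0-\mathcal E_1F_1(s_0)/F_1'(s_0)$ gives Roy's test its nominal level up to $O(\nu^{-4/3})$.

*Laguerre and Gaussian ensembles.* Since (3) is uniform, we may let $m\to\infty$, and then $n\to\infty$, with $p$ fixed. Let $\lambda_1$ be the largest of $p$ points with density proportional to $\prod_i\mathsf w(\lambda_i)\prod_{i<j}|\lambda_i-\lambda_j|^\beta$.

COROLLARY 1. *For every $\beta>0$ and $k\ge0$, as $p\to\infty$,*
$$P\{\lambda_1\le\mu_*+\sigma_*x\}=F_\beta(x)+\sum_{j=1}^k\mathcal D_jF_\beta(x)\Big|_{\eta=(\chi h,\,0,\,h)}+O(h^{k+1}),$$
*uniformly in $x\in\mathbb R$, in each of the following cases.*

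(a) *Laguerre: $\mathsf w(\lambda)=\lambda^{\beta(n-p+1)/2-1}e^{-\beta\lambda/2}$, uniformly in $n>p-1$. With $\xi=1/\sqrt{n'}+1/\sqrt{p'}$,*
$$\mu_*=(\sqrt{n'}+\sqrt{p'})^2,\quad \sigma_*=\mu_*^{1/2}\xi^{1/3},\quad h=\tfrac14\xi^{4/3},\quad \chi=4\sqrt{n'p'}/\mu_*.$$

(b) *Gaussian: $\mathsf w(\lambda)=e^{-\beta\lambda^2/4}$, with $\mu_*=2\sqrt{p'}$, $\sigma_*=p'^{-1/6}$, $h=\frac14p'^{-2/3}$ and $\chi=0$.*

*On bounded intervals the expansion may be differentiated any number of times.*

For $\beta=1,4$ this is the expansion that Bornemann (2024) derived under his "self-consistent expansion" and "linear form" hypotheses. We do not treat the lower eigenvalues, to which Bornemann (2026) extends the conjecture.

**3. Jacobi ensembles; preliminaries.** From now on $\beta$ is fixed, $\nu$ is large, and the roots have density (1). Constants $c,C$, and those implied by $O$ and $\asymp$, do not depend on $p,m,n$. We write $\langle x\rangle=(1+x^2)^{1/2}$ and
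$$\kappa=\beta/2,\qquad \alpha=2/\beta,\qquad N=\kappa p,\qquad d=K-p.$$

3.1. *Parameterizations.* Put $\theta=\theta_++\tau x$, and define polynomials in $x$ by
$$Q=(1+\eta_0x)(1-\eta_1x)=1+Q_1x+Q_2x^2,$$
$$Y_0=\tfrac\sigma2[(m-p)\theta-(n-p)(1-\theta)],\qquad Y=Y_0+\delta Q'.$$
Let $\Lambda=[\eta_0\eta_1p'(K-p')]^{1/2}$ and $\epsilon=1/\Lambda$. The next lemma is proved in the Appendix.

LEMMA 1. *We have $Y_0(0)=\Lambda$ and $Y_0^2-\Lambda^2Q=x+\eta_2x^2$. Moreover*
$$\eta_0\le\eta_2,\qquad \eta_1+\eta_2\asymp\epsilon^2\asymp\nu^{-2/3},\qquad \theta_+\asymp n/K,\qquad (1-\theta_+)n\le C(m-p).$$

The definitions also give
$$2Y_0'=-Q_2(K-2p'),\qquad Q_2p'=2Y_0'-\Lambda^2/p',\qquad Q_2pd=-\Lambda^2-2\delta Y_0'-\delta^2Q_2.\tag{4}$$

To speak of series in $\epsilon$, fix the ratios $p':m':n'$ and vary their common scale. Then $\eta_i/\epsilon^2$, $Y_0'/\epsilon$ and $1/(p'\epsilon^3)$ stay constant. By Lemma 1 and (4), these constants are bounded uniformly in the ratios. The coefficients of every series in $\epsilon$ below are polynomials in these constants, and so are uniformly bounded too.

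3.2. *The limit law.* Let
$$\mathcal L_0=\partial_x+\alpha\partial_w^2+(x-w^2)\partial_w.$$
Let $F(x,w)$ be the probability that the diffusion with this generator, started at $w$ at time $x$, never explodes to $-\infty$. We use two published results.

* Bloemendal and Virág (2013), Theorem 1.7: $\mathcal L_0F=0$, and $F(x,w)\to F_\beta(x)$ as $w\to\infty$. By parabolic regularity $F$ is smooth.
* Ramírez, Rider and Virág (2011), Theorem 1.3: as $s\to\infty$,
$$\log(1-F_\beta(s))\sim-\tfrac23\beta s^{3/2},\qquad \log F_\beta(-s)\sim-\tfrac1{24}\beta s^3.\tag{5}$$

We also use the standard interpolation inequality on a unit interval or square,
$$\|f\|_{C^r}\le C_r\|f\|_{C^0}^{1/2}\|f\|_{C^{2r}}^{1/2}.\tag{6}$$

*Related work.* Rates of order $p^{-2/3}$ were proved by El Karoui (2006) for complex Wishart matrices. Ma (2012) and Johnstone and Ma (2012) obtained them for real Wishart and Gaussian matrices of even dimension. For general $\beta$, Holcomb and Moreno Flores (2012) proved the Jacobi limit law, and Forrester and Trinh (2019) found the optimal centering of the level density for even $\beta$.

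Rigorous expansions of the distribution function have, to our knowledge, been confined to $\beta=2$. Bornemann (2024) proved Corollary 1 in that case for $k\le10$, verifying the form of the terms by computer algebra. See also Alexander and Bornemann (2026) and Liu, Mao and Zhang (2026). For the complex Jacobi ensemble, with $n$ proportional to $p$ and $m$ growing like a power of $p$, Didier et al. (2026) obtained one correction term with remainder $O(p^{-1})$.

**4. Strategy of proof.** We embed the law of $\theta_1$ in a function $G(x,w)$, from which it is recovered as $w\to\infty$. This function satisfies exactly a backward equation $\mathcal LG=0$, with $\mathcal L=\mathcal L_0+O(\epsilon)$ (Section 5).

We then construct a formal series $P$ of differential operators that carries solutions of $\mathcal L_0$ to solutions of $\mathcal L$ (Section 6). At $w=\infty$ it reduces to $1+\sum_j\mathcal D_j$.

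A truncation of $PF$ is thus an approximate solution. Itô's formula shows that it is close to $G$, once the boundary terms are controlled (Section 7).

*Relation to other work.* The function $G$ is a finite-$p$ counterpart of the spiked law $F$ of Bloemendal and Virág (2013). Equation (10) below is a null-vector equation in the sense of Belavin, Polyakov and Zamolodchikov (1984), and Lemma 3 expresses its conformal covariance. Such equations are known to be quantum Painlevé equations [Nagoya (2011), Rumanov (2012)]. The use of Virasoro operators on the endpoint of a gap goes back to Adler, Shiota and van Moerbeke (1995). Lemma 2 constructs a Whittaker vector; related constructions appear in Iorgov et al. (2025) and Nagoya (2026). The log-concavity of eigenvalue marginals used in Section 8 was observed by Baslingker, Krishnapur and Madiman (2024).

**5. A differential equation for finite $p$.** Let $(q_1,\dots,q_p)$ be Dirichlet$(\kappa,\dots,\kappa)$, independent of the roots. For $0<u<\theta<1$ put
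$$G=P\Big\{\theta_1<\theta,\ \sum_iq_i\frac{\theta_i-u}{\theta-\theta_i}\le0\Big\}.$$
This function is continuous and nondecreasing in $u$. It tends to $0$ as $u\downarrow0$, uniformly in $\theta$, and to $P\{\theta_1<\theta\}$ as $u\uparrow\theta$.

PROPOSITION 1. *The function $G$ is smooth, and is annihilated by*
$$\theta(1-\theta)\partial_\theta+(\theta-u)\big\{\alpha\,\partial_u\,u(1-u)\,\partial_u+[(m+n)u-n]\partial_u\big\}-(p-1)u(1-u)\partial_u.\tag{7}$$

Change variables to $x$ and $\omega=p\tau/(\theta-u)$, and write $\omega=\Lambda+w$. Then $\sigma$ times (7) becomes
$$\mathcal L=Q\partial_x+\alpha a\,\partial_\omega^2+b\,\partial_\omega,\tag{8}$$
$$a=\frac{\omega^3}{p}\,Q\Big(x-\frac p\omega\Big),\qquad b=-\Big(1-\frac2N\Big)Q\omega^2+2(Y-\alpha Q')\omega+Q_2p(d+\alpha).$$
Here $Q,Q',Y$ without arguments are evaluated at $x$. With $\Theta=-\omega\partial_\omega$, an equivalent form is
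$$\mathcal L=Q\partial_x-Q(1+\Theta/N)\omega^2\partial_\omega-\alpha Q'\Theta(\Theta-1)-2Y\Theta+Q_2p\,\partial_\omega(d-\alpha\Theta).\tag{9}$$

PROOF. Let $x_i=(\theta_i-\theta_+)/\tau$. For $z=x+y$ with $y>0$, set
$$M(x,y)=E\Big[\prod_i\Big(\frac{x-x_i}{z-x_i}\Big)^\kappa;\ x_1<x\Big].$$

*Integration by parts.* The one-point weight $\mathsf w$ in (1) satisfies $Q\mathsf w'/\mathsf w=-2\kappa Y$. Let $I$ be the integrand of $M$, including the density. Then $\sum_i\partial_{x_i}[Q(x_i)(z-x_i)^{-1}I]$ integrates to zero, because the bracket vanishes at both ends of the range of $x_i$.

Write $\Sigma_l=\sum_i(z-x_i)^{-l}$ for $l=1,2$, and $\Sigma_0=\sum_i(x-x_i)^{-1}$. After division by $I$, the contributions of the various factors are as follows.

| Factor | Contribution |
|---|---|
| vector field | $Q(z)\Sigma_2-pQ_2$ |
| Vandermonde | $\kappa Q(z)(\Sigma_1^2-\Sigma_2)-N(p-1)Q_2$ |
| weight | $-2\kappa Y(z)\Sigma_1+2NY'$ |
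| $\prod(z-x_i)^{-\kappa}$ | $\kappa Q(z)\Sigma_2-\kappa Q'(z)\Sigma_1+NQ_2$ |
| $\prod(x-x_i)^{\kappa}$ | $\kappa[Q(z)\Sigma_1-Q(x)\Sigma_0]/y-NQ_2$ |

The constants sum to $-Q_2Nd$, since $2Y'=-Q_2(d-p+1-\alpha)$. In the variables $(x,z)$,
$$\partial_zI=-\kappa\Sigma_1I,\qquad \partial_z^2I=\kappa(\Sigma_2+\kappa\Sigma_1^2)I,\qquad \partial_xI=\kappa\Sigma_0I.$$
Return to the variables $(x,y)$, and put $\vartheta=y\partial_y$ and $f=y\partial_y^2$. Multiplying the sum by $-y$, we obtain $\mathcal BM=0$, where
$$\begin{aligned}\mathcal B&=Q\partial_x-\alpha Q(z)f-[2Y(z)+Q_2y]\vartheta+Q_2Nd\,y\\&=Q\partial_x-\alpha Qf-\alpha Q'\vartheta(\vartheta-1)-2Y\vartheta+Q_2N\,y(1+\vartheta/N)(d-\alpha\vartheta).\end{aligned}\tag{10}$$

*Inversion.* We have $G=P\{x_1<x,\ \Omega\le\omega\}$, with $\Omega=p\sum_iq_i/(x-x_i)$. We use this formula to define $G$ for all real $\omega$; it vanishes for $\omega\le p\tau$. The Dirichlet integral $E(\sum q_ia_i)^{-N}=\prod a_i^{-\kappa}$ gives
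$$M=\int\phi_y\,d_\omega G,\qquad \phi_y(\omega)=(1+y\omega/p)^{-N}.$$
Direct differentiation shows that
$$\vartheta\phi_y=\omega\partial_\omega\phi_y,\qquad y(1+\vartheta/N)\phi_y=-\alpha\partial_\omega\phi_y,\qquad f\phi_y=-\kappa\omega^2\partial_\omega(1+\omega\partial_\omega/N)\phi_y.$$
So (10) yields
$$Q\,\partial_x\!\int\phi\,dG+\int\mathcal H\phi\,dG=0\tag{11}$$
for $\phi=\phi_y$, where $\mathcal H$ is a second-order operator in $\omega$ that does not involve $y$.

In the variable $\rho=1/\omega\in[0,1/(p\tau)]$, the operator $\rho^{-N}\mathcal H\rho^N$ has polynomial coefficients. The functions $\rho^{-N}\phi_y=(\rho+y/p)^{-N}$ span a dense subspace of $C^2$: expansion at $y=\infty$ shows that its closure contains all polynomials. Hence (11) holds, weakly in $x$, for every $\phi\in C_c^\infty(\mathbb R)$.

For a vector field $X$ in $\omega$ we have $\int X\phi\,dG=-\int\phi\,d(XG)$. Transposition therefore makes the replacements
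$$\vartheta\to\Theta,\qquad y(1+\vartheta/N)\to\alpha\partial_\omega,\qquad f\to(1+\Theta/N)\kappa\omega^2\partial_\omega,$$
which turn (10) into (9). Thus $\partial_\omega\mathcal LG=0$ as a distribution. Since $G$ vanishes for small $\omega$, we get $\mathcal LG=0$. Finally, $a>0$ on $0<u<\theta$, so $G$ is smooth there. □

**6. Reduction to the limiting equation.**

6.1. *The correction operators.* Define the quadratic polynomial $R$ and the coefficients $R_j$ by
$$R(z)=z+\eta_2z^2+\delta^2[3Q_2Q(z)-Q'(z)^2],\qquad R(z)/Q(z)=\sum_{j\ge1}R_jz^{j-1}.$$
Thus $R_j-1_{j=2}$ is a polynomial in $\eta$ whose terms have degree at least $\max(1,j-2)$.

Consider the Virasoro relations
$$[e_i,e_j]=(j-i)e_{i+j-1}+c_\beta\,j(j-1)(j-2)1_{i+j=2},\qquad c_\beta=\frac{13-6\kappa-6\alpha}{12}.$$
For $i\ge0$ the central term is absent, and we identify $e_i$ with the vector field $\zeta^i\partial_\zeta$.

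Let $\mathcal M$ be the module induced from a vector $\mathbf 1$ that is annihilated by
$$T_j=e_{-j}-\kappa1_{j=2},\qquad j\ge1.$$
By the Poincaré–Birkhoff–Witt theorem, the ordered monomials in $e_0,e_1,\dots$ form a basis of $\mathcal M$. We therefore identify $\mathcal M$ with the enveloping algebra of the polynomial vector fields. Put
$$\tilde T_j=e_{-j}+Q_1e_{1-j}+Q_2e_{2-j}-\kappa R_j,\qquad j\ge1.$$

LEMMA 2. *There is a unique formal series $U=\mathbf 1+U_1+U_2+\cdots$ with $\tilde T_jU=0$ for all $j\geq1$, where $U_k\in\mathcal M[\eta]$ is homogeneous of degree $k$ in $\eta$ and has no component along $\mathbf 1$. Each monomial in $U_k$ has at most $2k$ factors.*

PROOF. Fix $0<\rho<2$, and give $e_i$ the weight $i+\rho$ for $i\ge0$. Let $\mathcal M_t$ be the span of the monomials of weight at most $t$. Commutators lower the weight, so leading terms multiply as ordinary polynomials.

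*Step 1.* We claim that $T_j$ lowers the weight by at least $j-1+\rho$, and acts on leading terms as $(2j-1)\kappa\,\partial/\partial e_{j-1}$. Argue by induction on the number of factors, using
$$T_je_iX=e_iT_jX+(i+j)e_{i-j-1}X+c_\beta\,i(i-1)(i-2)1_{i=j+2}X.$$
If $X$ has weight $t$, the target weight is $t+i-j+1$. The last term falls below it, and so does the middle term when $i>j$. For $i\le j$, write $e_{i-j-1}=T_{j+1-i}+\kappa1_{i=j-1}$. Only the constant reaches the target weight, and it contributes $(2j-1)\kappa X$. This proves the claim.

It follows that only multiples of $\mathbf 1$ are annihilated by all the $T_j$, which gives uniqueness.

*Step 2.* Suppose that $r_j\in\mathcal M_{t-(j-1+\rho)}$ and
$$T_ir_j-T_jr_i=(i-j)r_{i+j+1}.\tag{12}$$
We show that $r_j=T_jX$ for some $X\in\mathcal M_t$. Because $\rho<2$, the right side of (12) does not contribute at the top weight. By Step 1, the top parts of the $r_j/((2j-1)\kappa)$ form a closed polynomial one-form. They are therefore the partial derivatives of a polynomial $X'$ of weight $t$.

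The differences $r_j-T_jX'$ again satisfy (12), with a smaller $t$. The weights form a discrete set, so the process terminates.

*Step 3.* We have $[Q\zeta^{-i}\partial,Q\zeta^{-j}\partial]=(i-j)Q^2\zeta^{-i-j-1}\partial$, and no central term arises. Also $R_l+Q_1R_{l-1}+Q_2R_{l-2}=0$ for $l\ge4$, since $R$ is quadratic. Hence
$$[\tilde T_i,\tilde T_j]=(i-j)(\tilde T_{i+j+1}+Q_1\tilde T_{i+j}+Q_2\tilde T_{i+j-1}).\tag{13}$$
The part of $\tilde T_j$ of degree $0$ in $\eta$ is $T_j$. By Step 1, $e_i$ raises the weight by at most $i+2$, for every $i\in\mathbb Z$. So the part of $\tilde T_j$ of degree $l\ge1$ raises it by at most $l(2+\rho)-(j-1+\rho)$.

Suppose that $U_l$ has been found for $l<k$, with weight at most $l(2+\rho)$. Let $-r_j$ be the degree $k$ part of $\tilde T_j(\mathbf 1+\dots+U_{k-1})$. Then (13) gives (12), and Step 2 supplies $U_k$, of weight at most $k(2+\rho)$. Its monomials have at most $k(2+\rho)/\rho$ factors. Now let $\rho\uparrow2$. □

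*We define $\mathcal D_k$ as the image of $U_k$ under $e_i\mapsto x^i\partial_x$.* It has type $k$.

For $k=1$ the equations read $T_1U_1=-Q_1e_0$, $T_3U_1=\kappa(\eta_2-2Q_1)$, and $T_jU_1=0$ otherwise. The only nonzero values of the $T_j$ on $e_2$ and $e_0^2$ are $T_1e_2=3e_0$, $T_3e_2=5\kappa$ and $T_1e_0^2=2\kappa e_0$. Hence
$$U_1=\frac{\eta_2-2Q_1}{5}\,e_2+\frac{Q_1-3\eta_2}{5\beta}\,e_0^2,$$
which is the stated $\mathcal D_1$.

REMARK. In the Gaussian case $Q=1$, the next step gives
$$\frac{U_2}{\eta_2^2}=\frac{e_2^2}{50}-\frac{3\alpha}{50}e_2e_0^2+\frac{9\alpha^2}{200}e_0^4-\frac3{35}e_3+\frac{39\alpha}{175}e_1e_0+\frac{\alpha(90c_\beta-78)}{175}e_0.$$
For $\beta=1,2$ this agrees with the tables in Bornemann (2026).

6.2. *Action on functions of $(x,y)$.* With $z=x+y$, $\Delta_1=\frac12-\frac\kappa4$ and $\Delta_2=\frac{3\kappa}4-\frac12$, define for polynomials $\psi$
$$\pi(\psi)=\psi(x)\partial_x+\frac{\psi(z)-\psi(x)}{y}\Big(\vartheta-\frac\kappa2\Big)+\Delta_1\psi'(x)+\Delta_2\psi'(z).$$
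Put $\Gamma=\alpha\partial_y^2-y^{-1}\partial_x$. Conjugate by $y^{\kappa/2}$ and use the variables $(x,z)$. The two operators become
$$\pi(\psi)=[\psi(x)\partial_x+\Delta_1\psi'(x)]+[\psi(z)\partial_z+\Delta_2\psi'(z)],\qquad \Gamma=\alpha\partial_z^2+\frac{\partial_x}{x-z}-\frac{\Delta_1}{(x-z)^2}.\tag{14}$$
In particular $\pi$ is a representation, and it extends to $\mathcal M$.

LEMMA 3. *For $X\in\mathcal M$ there is a polynomial $V_X$ in $x,\partial_x,y,\vartheta$ such that*
$$\Gamma\pi(X)=\sum_{j\ge1}z^{j-1}\pi(e_{-j}X)+V_X(\Gamma-\kappa z).$$

PROOF. Introduce the polynomial
$$\psi_z(\zeta)=\frac{\psi'(\zeta)-2\psi'(z)}{\zeta-z}+\frac{\psi(\zeta)-\psi(z)}{(\zeta-z)^2}.$$
It satisfies $\psi_z(z)=\frac32\psi''(z)$ and $\psi_z'(z)=\frac23\psi'''(z)$.

Work with the forms (14), and write $\Gamma=\alpha\partial_z^2+\Gamma_1$. Since $\alpha(1+2\Delta_2)=\frac32$ and $\Delta_2(\alpha-\frac23)=c_\beta$, we find
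$$[\Gamma_1,\pi(\psi)]=2\psi'(z)\Gamma_1+\psi_z(x)\partial_x+\Delta_1\psi_z'(x),$$
$$[\alpha\partial_z^2,\pi(\psi)]=2\psi'(z)\alpha\partial_z^2+\psi_z(z)\partial_z+\Delta_2\psi_z'(z)+c_\beta\psi'''(z).$$
For $\psi=\zeta^i$ we have $\psi_z=\sum_{1\le j<i}(i+j)z^{j-1}\zeta^{i-j-1}$. Adding the two displays,
$$\Gamma\pi(e_i)=[\pi(e_i)+2iz^{i-1}]\Gamma+\sum_{1\le j<i}(i+j)z^{j-1}\pi(e_{i-j-1})+c_\beta\,i(i-1)(i-2)z^{i-3}.$$

The lemma holds for $X=\mathbf 1$. Assume it for $X$, and multiply the last display on the right by $\pi(X)$. We have
$$[\pi(e_i)+2iz^{i-1}]z^{l-1}=z^{l-1}\pi(e_i)+(2i+l-1)z^{i+l-2}.$$
On setting $j=i+l-1$ in the last term, the coefficient of $z^{j-1}$ becomes $\pi(e_ie_{-j}X+[e_{-j},e_i]X)$. This is $\pi(e_{-j}e_iX)$, as required. □

6.3. *The formal solution.* Let $\mathcal A$ be the algebra generated by $x,\partial_x,\partial_w$ and $w\partial_w$. For $P\in\mathcal A$, let $P^\circ$ denote its restriction to functions of $x$ alone.

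PROPOSITION 2. *We have $\mathcal L=\mathcal L_0+O(\epsilon)$, coefficient by coefficient. There is a formal series $P=1+\sum_{j\ge1}\epsilon^jP_j$, with $P_j\in\mathcal A$, such that*
$$\mathcal L(PF)=0\ \text{ in each order of }\epsilon,\qquad P^\circ=1+\sum_{k\ge1}\mathcal D_k.$$

PROOF. We conjugate $\mathcal L$ twice.

*From $\mathcal L$ to $\mathcal B$.* For a constant $t$, map an operator $X$ in $(x,y)$ to $y^{-1}Xy$, and then substitute $y\mapsto\alpha\partial_w$, $\partial_y\mapsto-\kappa(w+t)$. This defines a homomorphism $\iota_t$ on the algebra generated by $x,\partial_x,y,\vartheta,f$, with
$$\iota_ty=\alpha\partial_w,\qquad \iota_t\vartheta=-(w+t)\partial_w,\qquad \iota_tf=\kappa(w+t)^2\partial_w.$$
Note that $\iota_\Lambda X=\iota_0(e^{\kappa\Lambda y}Xe^{-\kappa\Lambda y})$.

Let $b_l$ be the polynomial of degree $l+1$ with $b_l(0)=0$ and $b_l(t+1)-b_l(t)=(-1)^{l+1}t^l/l$. Set $\Phi(t)=\exp\sum_{l\ge1}N^{-l}b_l(t)$, so that
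$$\Phi(t+1)=(1+t/N)\Phi(t).$$
We have $\Theta=\iota_\Lambda\vartheta=-(\epsilon^{-1}+w)\partial_w$ and $1/N=O(\epsilon^3)$. So the $l$th term in the exponent of $\Phi=\Phi(\Theta)$ is $O(\epsilon^{2l-1})$. Hence $\Phi=1+O(\epsilon)$ is a formal series over $\mathcal A$, and $\Phi^\circ=1$.

The functional equation gives
$$\Phi\,\partial_\omega\,\Phi^{-1}=\partial_\omega(1+\Theta/N),\qquad \Phi\,(1+\Theta/N)\omega^2\partial_\omega\,\Phi^{-1}=\omega^2\partial_\omega.$$
Comparing (9) with (10), we get $\Phi\mathcal L\Phi^{-1}=\iota_\Lambda\mathcal B$.

*Removing the weight.* Let $g=Y/Q=\Lambda+O(\epsilon)$, and put $S=\kappa\int_x^z(g-\Lambda)$. This series is $O(\epsilon)$, and its coefficients are polynomials divisible by $y$.

Conjugation by $e^{\kappa\Lambda y+S}$ replaces $\partial_y$ by $\partial_y-\kappa g(z)$, and $\partial_x$ by $\partial_x-\kappa g(z)+\kappa g(x)$. It takes $\mathcal B$ to
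$$\tilde{\mathcal B}=Q(x)\partial_x-\alpha Q(z)f-Q_2y\vartheta+\frac{\kappa y}{Q(z)}\big[Y^2+2\delta(Y'Q-YQ')+Q_2pd\,Q\big](z).$$
By (4) and Lemma 1, the bracket equals $R(z)$. At $\eta=0$ the operator reduces to $\mathcal B_0=-y(\Gamma-\kappa z)$, and $\iota_0\mathcal B_0=\mathcal L_0$. Thus
$$\mathcal L=\Phi^{-1}\,\iota_0(e^{-S}\tilde{\mathcal B}e^{S})\,\Phi=\mathcal L_0+O(\epsilon).$$

*Conclusion.* Since $\pi(e_0)=\partial_x$ and $\pi(e_1)=x\partial_x+\vartheta$,
$$-\tilde{\mathcal B}=y\big[Q(z)\Gamma+(Q_1+Q_2z)\pi(e_0)+Q_2\pi(e_1)-\kappa R(z)/Q(z)\big].$$
Apply Lemma 3, and use $y\vartheta=(\vartheta-1)y$. For some series $V$ we get
$$\tilde{\mathcal B}\pi(U)=-y\sum_{j\ge1}z^{j-1}\pi(\tilde T_jU)+V\mathcal B_0=V\mathcal B_0.$$
So $P=\Phi^{-1}\iota_0(e^{-S}\pi(U))$ satisfies $\mathcal LP=\Phi^{-1}\iota_0(e^{-S}V)\mathcal L_0$. Finally, $\Delta_1+\Delta_2=\kappa/2$ gives $(\iota_0\pi(e_i))^\circ=x^i\partial_x$, whence the formula for $P^\circ$. □

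**7. Bounds for the diffusions.** Consider the diffusion $W$ with generator $Q^{-1}\mathcal L$, killed when it reaches $u=0$. By (8), $\mathcal L\log\omega\le b/\omega$. For $N\ge2$ this is bounded above, locally uniformly in $x$. So $W$ does not reach $+\infty$, and $G(x,W_x)$ is a bounded martingale. The limiting diffusion is killed when it explodes.

For finite $p$ we take $L=\log^3\Lambda$, so that $e^{-c\sqrt L}$ is smaller than every power of $\epsilon$. By Proposition 2, for $|x|\le L$,
$$Q=1+O(\epsilon L^2),\qquad a=1+O(\epsilon L^2\langle w\rangle^3),\qquad b=x-w^2+O(\epsilon L^2\langle w\rangle^2).\tag{15}$$
These estimates may be differentiated in $w$. Since $a$ vanishes at $u=0$, killing takes place in the region $w\le-\epsilon^{-1/4}$.

7.1. *Surviving paths.*

LEMMA 4. *Consider either the limiting diffusion with any large $L$, or the finite-$p$ diffusion with $L=\log^3\Lambda$. For any starting point at a time $x_0\le L/2$,*
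$$P\{W\text{ is alive at time }L,\ W_L\le0\}\le Ce^{-c\sqrt L}.$$

PROOF. Choose a smooth $\Psi>0$, equal to $1+1/|Z|$ for $Z\le-1$ and to $e^{-Z}$ for $Z\ge1$. We require that its only critical point be a nondegenerate maximum at $0$. Put $Z=w+\sqrt x$ and $\psi=\Psi(Z)$, for $L/2\le x\le L$. Then
$$\mathcal L_0\psi=\alpha\Psi''+\Big[Z(2\sqrt x-Z)+\frac1{2\sqrt x}\Big]\Psi'.$$
For large $L$, this is at most

* $-1$ when $Z\le-1$;
* $-c+C|Z|-c\sqrt xZ^2+C/\sqrt x$, and hence $-c/2$, when $|Z|\le1$;
* $(\alpha-\frac12\sqrt x)\psi$ when $1\le Z\le\frac32\sqrt x$.

Thus $\mathcal L_0\psi\le-c\psi$ for $Z\le\frac32\sqrt x$. In this region (15) gives $|(Q^{-1}\mathcal L-\mathcal L_0)\psi|\le C\epsilon L^C\psi$.

For $Z\ge\frac32\sqrt x$, either generator applied to $\psi$ is $O(Z^4e^{-Z})=O(e^{-1.05\sqrt L})$. Dynkin's formula on $[L/2,L]$ now yields
$$E[\psi(L,W_L);\ \text{alive}]\le Ce^{-cL}+Ce^{-1.05\sqrt L}.$$
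It remains to note that $\psi(L,w)\ge ce^{-\sqrt L}$ for $w\le0$. □

7.2. *The limiting solution.*

LEMMA 5. *For each fixed $P\in\mathcal A$ the following hold.*

(a) $|PF|+\langle w\rangle^2|\partial_wPF|+\langle w\rangle^3|\partial_w^2PF|\le C\langle x\rangle^C$, *and* $PF\to P^\circ F_\beta$ *as* $w\to\infty$.

(b) $|P(1-F)|\le Ce^{-c\sqrt x}$ *for $x\ge1$, $w\ge0$.*

(c) $|PF|\le Ce^{-cw^2}$ *for $w\le-C\langle x\rangle$.*

*Moreover, $|F_\beta^{(l)}(x)|\le C_le^{-c|x|^{3/2}}$ for $l\ge1$.*

PROOF. *Tails of $F$.* Let $L$ be large, and let $\psi=e^{-\sqrt L(w+1)}$ on $x\ge L$, $w\ge-1$. Then
$$\mathcal L_0\psi=\sqrt L(\alpha\sqrt L+w^2-x)\psi.$$
This is negative unless $w\ge\sqrt{x/2}$, and there it is at most $Ce^{-\sqrt x}$. So from $(L,w)$ with $w\ge0$, the probability of ever reaching $-1$ is at most $e^{-\sqrt L}+C\int_L^\infty e^{-\sqrt x}dx$. This proves (b) for $P=1$.

In elapsed time $t$ the diffusion solves
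$$dW=(x+t-W^2)\,dt+\sqrt{2\alpha}\,dB_t.$$
Suppose that $w\le-C\langle x\rangle$ and $\sup_{t\le1}|\sqrt{2\alpha}B_t|\le|w|/2$. Then $V=W-\sqrt{2\alpha}B$ satisfies $V'\le-V^2/8$, and it explodes before time 1. This proves (c) for $P=1$.

*Derivatives in $x$.* Let $\pi_T(x)$ be the probability of explosion at an elapsed time in $(T-1,T]$, so that $1-F=\sum_{T\ge1}\pi_T$. A shift of $x$ adds a constant drift to the Brownian motion. The Cameron–Martin formula and the Cauchy–Schwarz inequality therefore give
$$|\partial_x^l\pi_T|\le C_lT^{l/2}\pi_T^{1/2}.$$
For $T\ge C\langle x\rangle$, apply Lemma 4 and the first tail bound with $L=x+T-1$. They give $\pi_T\le Ce^{-c\sqrt T}$. Summing over $T$, we obtain $|\partial_x^lF|\le C\langle x\rangle^C$, uniformly in $w$.

*Derivatives in $w$.* Put $F_{l,j}=\partial_x^l\partial_w^jF$. We show, by induction on $j\ge1$ and then on $l$, that
$$|F_{l,j}|\le C\langle x\rangle^C\langle w\rangle^{-j-1}.\tag{16}$$
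Differentiating $\mathcal L_0F=0$ shows that $g=F_{l,j}$ satisfies
$$\alpha g'+(x-w^2)g=-F_{l+1,j-1}-lF_{l-1,j}+2(j-1)wF_{l,j-1}+(j-1)(j-2)F_{l,j-2}.$$
By induction the right side is at most $D\langle w\rangle^{1-j}$ in modulus, with $D=C\langle x\rangle^C$. Also $g$ has a primitive bounded by $D$.

Let $w_0=C_j\langle x\rangle^{1/2}$, with $C_j$ large. Every interval of length $1/\langle x\rangle$ contains a point where $|g|\le2D\langle x\rangle$. Gronwall's inequality then gives $|g|\le CD\langle x\rangle$ on $[-w_0,w_0]$.

For $|w|\ge w_0$, put $\bar g=D'|w|^{-j-1}$, where $D'$ is a large multiple of $D\langle x\rangle w_0^{j+1}$. Wherever $|g|\ge\bar g$, the equation gives $\alpha(\log|g|)'\ge w^2/4$, so $|g|/\bar g$ is increasing there. If this happened at some $w\geq w_0$, then $g$ would grow without bound, and so would its primitive. If it happened at some $w\leq-w_0$, it would persist up to $-w_0$ and contradict the previous bound. This proves (16), and (a) follows.

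*Interpolation.* In the coordinates $(x,\operatorname{arsinh}w)$, every derivative of $F$ is $O(\langle x\rangle^C)$. In these coordinates $\partial_w$ and $w\partial_w$ have coefficients with bounded derivatives. So (6) extends (b) and (c) to general $P$. The last assertion follows in the same way from (5). □

7.3. *The right tail for finite $p$.*

LEMMA 6. *For $L=\log^3\Lambda$ and $w\ge0$, we have $1-G(L,w)\le C\nu e^{-\sqrt L/2}$.*

PROOF. In the variables $t=\operatorname{logit}\theta$ and $v=\operatorname{logit}u<t$, the operator (7) is $\partial_t+\mathsf a\,\partial_v^2+\mathsf b_0\partial_v$, where
$$\mathsf a=\alpha\theta(1-e^{v-t})(1+e^{-v}),\qquad \mathsf b_0=\theta(1-e^{v-t})(m-ne^{-v})-(p-1).$$
Let $t_1$ correspond to $x=L$, and let $v_1<v_2$ correspond to $w=-1,0$ at that time.

We have $\partial_wv=\sigma\omega/a$ and $\partial_xv=(\omega^2/p)\partial_wv$. So (15) gives, at $t=t_1$ and for $v\in[v_1,v_2]$,
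$$v_2-v_1\sim\sigma\Lambda,\qquad \mathsf a\sim\alpha\sigma\Lambda^2,\qquad \mathsf b_0\sim\Lambda L.$$
Take $\ell=\sqrt L/(\sigma\Lambda)$, which exceeds 1 because $\sigma=\eta_0+\eta_1=O(\epsilon^2)$. Then
$$\mathsf b:=\mathsf b_0-\ell\mathsf a=\theta(1-e^{v-t})\big[m-\alpha\ell-(n+\alpha\ell)e^{-v}\big]-(p-1)$$
is positive on $\{t_1\}\times[v_1,v_2]$. In particular the square bracket is positive for $v\ge v_1$.

On the region $t\ge t_1$, $v_1\le v<t$, the function $\mathsf b$ is therefore nondecreasing in both directions $(1,0)$ and $(1,1)$. Hence
$$\mathsf b\ge0\quad\text{for }v_1\le v\le v_2+t-t_1.\tag{17}$$

Next take $t=t_1$ and $v\ge v_2$. Clearly $-\mathsf b\le p$. Expanding the product and comparing with the value at $v_2$ also gives $-\mathsf b\le(1-\theta)me^v$. The inequality $\mathsf b_0(t_1,v_2)\ge0$ and Lemma 1 show that
$$(1-\theta)me^{v_2}\le m-p+1+(1-\theta)n\le C(m-p).$$
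Thus $-\mathsf b(t_1,v)\le C\nu e^{v-v_2}$. By monotonicity,
$$-\mathsf b(t,v)\le C\nu e^{v-v_2-(t-t_1)}\quad\text{for }v\ge v_2+t-t_1.\tag{18}$$

The operator (7) multiplies $e^{-\ell v}$ by $-\ell\mathsf b$. By (17) and (18), it sends
$$\psi=e^{-\ell(v-v_1)}+C\nu e^{-\ell(v_2-v_1+t-t_1)}$$
to a nonpositive function. So $1-G-\psi$ is a bounded submartingale along the diffusion stopped at $v_1$, and it is nonpositive at $v_1$.

As $t\to\infty$, $G$ converges to the continuous distribution function
$$G_\infty(v)=P\Big\{\sum_iq_i\frac{\theta_i-u}{1-\theta_i}\le0\Big\}.$$
The convergence is uniform, by monotonicity in $v$. Passing to the limit in the equation gives $\mathsf aG_\infty''+\mathsf b_0G_\infty'=0$, with coefficients taken at $t=\infty$. By (17), $G_\infty''\le-\ell G_\infty'$ for $v\ge v_1$, and so $1-G_\infty\le e^{-\ell(v-v_1)}$.

Optional stopping now yields $1-G\le\psi$. Since $\ell(v_2-v_1)\sim\sqrt L$, the lemma follows. □

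**8. Convergence: Theorems 2 and 3.**

8.1. *The linear scale.* Fix $J$, and put $\tilde G=F+\sum_{j=1}^J\epsilon^jP_jF$. By Proposition 2 and Lemma 5(a),
$$|\tilde G|\le CL^C,\qquad |\mathcal L\tilde G|\le C\epsilon^{J+1}L^C\qquad\text{for }|x|\le L.$$
Start $W$ at $(x_0,w_0)$, with $|x_0|\le L/2$ and $w_0>0$. Let $T$ be the earlier of $L$ and the killing time. Itô's formula gives
$$(G-\tilde G)(x_0,w_0)=E(G-\tilde G)(T,W_T)+E\int_{x_0}^TQ^{-1}\mathcal L\tilde G\,dx.$$

The first expectation is smaller than every power of $\epsilon$, as we see by considering three cases.

* If $W$ is killed, then $G=0$ and $W_T\le-\epsilon^{-1/4}$, so Lemma 5(c) applies.
* The event that $W$ survives with $W_L\le0$ is negligible, by Lemma 4.
* If $W_L>0$, then $G$ is close to 1 by Lemma 6. So is $\tilde G$, by Lemma 5(b) and the fact that $P_j1=0$.

Now let $w_0\to\infty$ and take $J=2k+3$. For $|x|\le L/2$ we obtain
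$$P\{\theta_1\le\theta_++\tau x\}=F_\beta(x)+\sum_{j=1}^{k+1}\mathcal D_jF_\beta(x)+O(\epsilon^{2k+4}L^C).$$
The last term of the sum is uniformly $O(\epsilon^{2k+2})$, so (3) holds on this interval. Outside it, (3) follows from the monotonicity of distribution functions, together with (5) and the decay of $F_\beta^{(l)}$.

8.2. *The logit scale.* The point $\operatorname{logit}\theta=\mu+\sigma s$ corresponds to the solution $x(s)$ of $x'=Q(x)$, $x(0)=0$. Thus
$$x(s)=s+\tfrac12(\eta_0-\eta_1)s^2+\cdots,$$
where the term of degree $j$ in $\eta$ is a multiple of $s^{j+1}$.

Substitute this in (3), apply Taylor's formula, and collect the terms of each degree in $\eta$. This defines operators $\mathcal E_j$ of type $j$, with $\mathcal E_1$ as stated. Let $\rho_k=H-F_\beta-\sum_{j\le k}\mathcal E_jF_\beta$. For $|s|\le L$ the Taylor remainder loses at most a power of $L$, which we remove as before by keeping one extra term. Monotonicity handles the remaining $s$. Hence
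$$\sup_s|\rho_k(s)|\le C\nu^{-2(k+1)/3}.\tag{19}$$

*Tails.* The variables $t_i=\operatorname{logit}\theta_i$ have density proportional to
$$\prod_i\frac{e^{\kappa nt_i}}{(1+e^{t_i})^{\kappa(m+n)}}\prod_{i<j}\sinh^\beta\frac{t_i-t_j}2,\qquad t_1>\dots>t_p.$$
This density is log-concave. Marginals of log-concave functions are log-concave [Prékopa (1973)], so $H$ and $1-H$ are log-concave.

Given $\lambda$, use (5) to choose $s_0>0$ with $1-F_\beta(s_0)<e^{-\lambda s_0}(1-F_\beta(0))$. By (19), the same inequality holds for $H$ when $\nu$ is large. Concavity then gives $1-H(s)\le e^{-\lambda s}$ for $s\ge s_0$. The left tail is treated in the same way, and therefore
$$|\rho_k(s)|\le Ce^{-\lambda|s|}.\tag{20}$$

*Derivatives.* Rescaling the roots in (1) shows that
$$P\{\theta_1\le\theta\}=\theta^{\kappa np}\int_{[0,1]^p}\prod_i(1-\theta y_i)^{\kappa(m-p+1)-1}\,d\varpi(y),$$
where $\varpi$ is a positive measure not depending on $\theta$. The right side is analytic for $|\theta|<1$, $\operatorname{Re}\theta>0$.

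Put $\xi=(\arg\theta)^2/(2(1-|\theta|))$. Then $|1-\theta y_i|\le1-|\theta|(1-\xi)y_i$. Comparing with the probability at the real point $|\theta|(1-\xi)$, we see that the modulus of the right side is at most $(1-\xi)^{-\kappa np}$ when $\xi<1$.

If $\operatorname{logit}\theta=t+it'$ with $|t'|\le\frac14$, then
$$1-|\theta|\ge\frac1{2(1+e^t)},\qquad |\arg\theta|\le\frac{2|t'|}{1+e^t},\qquad\text{so that}\quad \xi\le\frac{4t'^2}{1+e^t}.$$
By Lemma 1, $np\sigma^2(1-\theta_+)=np\,\eta_0\eta_1/\theta_+\asymp\Lambda^2$. Hence $H$ is bounded on the complex disc of radius $\epsilon e^{-\sigma|s|}$ about each real $s$. Cauchy's estimate gives
$$|H^{(l)}(s)|\le C_l\Lambda^le^{l\sigma|s|}.\tag{21}$$

Apply (6) on $[s,s+1]$, using (21) and the geometric mean of (19) and (20). For any $k'$ and $\lambda'$, and large $\nu$,
$$|\rho_{k'}^{(r)}(s)|\le C\nu^{r/3-(k'+1)/6}e^{(1/2-\lambda'/4)|s|}.$$
Take $k'$ and $\lambda'$ large. The terms with $k<j\le k'$ satisfy the bound in (2) by Lemma 5. This completes the proof of Theorem 2. □

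8.3. *Summing up.*

PROOF OF THEOREM 3. Write $h=\nu^{-2/3}$. If the theorem fails, there is a sequence with $\nu\to\infty$, and numbers $a,b$, along which
$$\sup_s|H(s)-F_\beta(a+(1+b)s)|=o(h).$$
Since $H-F_\beta=O(h)$, convergence of types gives $a,b\to0$. Evaluating at two points where $F_\beta'>0$ then gives $a,b=O(h)$.

By Lemma 1, the coefficient of $\partial_s^2$ in $\mathcal E_1$ has exact order $h$. Divide by $h$, use (2) with $k=1$, and pass to a subsequence. We obtain
$$F_\beta''=(c_0+c_1s+c_2s^2)F_\beta'.$$
So $F_\beta'$ is the exponential of a polynomial. This contradicts the exponent $3/2$ in (5). □

PROOF OF COROLLARY 1. As $m\to\infty$, the points $m\theta_i$ converge in law to the Laguerre ensemble. Also $m\theta_+\to\mu_*$, $m\tau\to\sigma_*$ and $\eta\to(\chi h,0,h)$, while $\nu^{-2/3}\asymp h$. So (3) gives case (a).

As $n\to\infty$, the points $(\lambda_i-n)/\sqrt n$ converge in law to the Gaussian ensemble, and the constants converge to those of case (b).

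On bounded intervals, (21) bounds the $l$th derivative in $x$ by $C_lh^{-l/2}$. This bound passes to both limits, and (6) gives the assertion about derivatives. □

## APPENDIX

**Proof of Lemma 1.** The half-angle formulas give
$$\theta_+\theta_-=\frac{(n-p)^2}{K^2},\qquad (1-\theta_+)(1-\theta_-)=\frac{(m-p)^2}{K^2},\qquad \theta_+-\theta_-=\frac{4\sqrt{p'm'n'(K-p')}}{K^2}.$$
The first two identities and $\theta_+>\theta_-$ show that $Y_0(0)>0$.

Since $\eta_0\eta_1Q=\sigma^2\theta(1-\theta)$, both $Y_0^2-\Lambda^2Q$ and $\frac14\sigma^2K^2(\theta-\theta_+)(\theta-\theta_-)$ are quadratics in $\theta$. They agree at $\theta=0$, at $\theta=1$ and in their leading coefficients. The second equals $x+\eta_2x^2$, by the definition of $\sigma$. Setting $x=0$ gives $Y_0(0)=\Lambda$.

We have $p\le m$, $p<n+1$, $K-p'\asymp K$ and $\nu\asymp p(m-p)/m$. The addition formulas for $\sin\frac{\varphi+\gamma}2$ and $\cos\frac{\varphi-\gamma}2$ give $\theta_+\asymp n/K$ and $1-\theta_-\asymp m/K$. Consequently
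$$1-\theta_+\asymp\frac{(m-p)^2}{mK},\qquad \theta_+-\theta_-\asymp\Big(\frac{pmn}{K^3}\Big)^{1/2}.$$
In particular $(1-\theta_+)n\le C(m-p)$. Substitution in the definitions yields
$$\eta_1\asymp\nu^{-2/3}\Big(\frac{pn}{mK}\Big)^{1/2},\qquad \eta_2\asymp\nu^{-2/3}\Big(\frac{m-p}m\Big)^2,\qquad \eta_0\eta_1\asymp\frac{\nu^{2/3}}{pK}.$$
The last relation shows that $\Lambda^2\asymp\nu^{2/3}$. If $p\le m/2$ then $\eta_2\asymp\nu^{-2/3}$, and otherwise $\eta_1\asymp\nu^{-2/3}$. Finally, $\eta_0\le\eta_2$ because $\theta_-\ge0$. □
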